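\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}
\title{Stationary shocks of the asymmetric exclusion process\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the asymmetric exclusion process on $\ZZ^d$ with drift along a coordinate axis. For nearest neighbour jumps, $d\ge6$ and every $0<\rho<1/2$, we construct stationary measures which tend to the Bernoulli measure of density $\rho$ on one side of a hyperplane and to that of density $1-\rho$ on the other. On $\ZZ$ such measures do not exist. The new measures are extremal, are not product measures, and attract the step initial distributions. Every stationary shock invariant under transverse translations is a mixture of them. The proof rests on a variance bound, uniform in time, which holds whenever the transverse random walk is strongly transient. It therefore also covers some fractional kernels in dimensions two and three.
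\end{abstract}

\section{Introduction}
Fix $d\ge2$ and $r>l\ge0$, and write the points of $\ZZ^d$ as $x=(x_1,\tilde x)$ with $\tilde x\in\ZZ^{d-1}$. The asymmetric exclusion process is the Feller process on $\Omega=\{0,1\}^{\ZZ^d}$ generated by
\begin{equation}\label{eq:gen}
Lf(\eta)=\sum_{x,y}c(y-x)\,\eta(x)\big(1-\eta(y)\big)\big(f(\eta^{x,y})-f(\eta)\big),
\end{equation}
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. We take the drift along the first axis:
\[
c(e_1)=r,\qquad c(-e_1)=l,\qquad c(0,w)=\kappa(w),\quad w\in\ZZ^{d-1},
\]
and $c=0$ otherwise. Here $\kappa$ is nonnegative, even and summable, $\kappa(0)=0$, and the support of $\kappa$ generates $\ZZ^{d-1}$. The main example is the nearest neighbour process, in which $\kappa(w)>0$ exactly when $|w|=1$. Let $P_t$ be the semigroup generated by $L$, and let
\[
p_t(w)=\frac1{(2\pi)^{d-1}}\int_{[-\pi,\pi]^{d-1}}e^{iw\cdot\xi}e^{-t\psi(\xi)}\,d\xi,\qquad \psi(\xi)=\sum_w\kappa(w)(1-\cos w\cdot\xi),
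\]
be the transition probability of the random walk on $\ZZ^{d-1}$ with jump rates $\kappa$.

The Bernoulli product measures $\nu_\lambda$, $0\le\lambda\le1$, are stationary and carry the current $J(\lambda)=(r-l)\lambda(1-\lambda)$. Let $(\tau_z\eta)(x)=\eta(x+z)$, and call a measure \emph{planar} if it is invariant under all $\tau_{(0,w)}$, $w\in\ZZ^{d-1}$. For $0<\rho<1/2$, a \emph{stationary shock} is a planar stationary probability measure $\mu$ such that
\begin{equation}\label{eq:shock}
\lim_{n\to-\infty}\tau_{ne_1}\mu=\nu_\rho,\qquad \lim_{n\to\infty}\tau_{ne_1}\mu=\nu_{1-\rho}.
\end{equation}
The set of these measures is denoted by $\cS_\rho$.

On the hydrodynamic scale the process with finite range jumps follows the Burgers equation $u_t+\partial_{x_1}J(u)=0$ \cite{Rez}, for which the step from $\rho$ to $1-\rho$ is a standing entropy shock. Whether this shock survives on the scale of the lattice is part of the problem of describing all stationary measures. On $\ZZ$ it does not. Liggett \cite{L76} showed that the only extremal stationary measures are the Bernoulli measures and the blocking measures, which connect the densities $0$ and $1$; see \cite{BLM} for jumps of finite range. Andjel, Bramson and Liggett \cite{ABL} proved that the process started from the step converges to the mixture $\frac12\nu_\rho+\frac12\nu_{1-\rho}$. The reason is that the shock wanders diffusively \cite{FF}. It becomes stationary only in a frame that follows it \cite{FKS}, and the same is true for the stochastic Burgers equation on the line \cite{DR}.

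For $d\ge2$ the translation invariant stationary measures were found in \cite{L76}. Bramson and Liggett \cite{BL} determined which product measures are stationary and began the study of stationary measures invariant under the translations orthogonal to a given vector. They left the description of the stationary measures open. Strips are treated in \cite{ABBS}, and recent progress such as \cite{Mou} concerns fluctuations around the Bernoulli measures. To our knowledge, $\cS_\rho$ was not known to be nonempty in any dimension, and no extremal stationary measure other than a product measure was known for the nearest neighbour process with $d\ge2$.

Our assumption is that the transverse walk is strongly transient:
\begin{equation}\label{ass:A}
\int_0^\infty t\,p_t(0)\,dt<\infty.\tag{\textbf{A}}
\end{equation}
For nearest neighbour jumps $p_t(0)\approx(1+t)^{-(d-1)/2}$, so \eqref{ass:A} means $d\ge6$. For the fractional kernels $\kappa(w)\approx|w|^{-(d-1)-\alpha}$, $0<\alpha<2$, it means $d-1>2\alpha$.

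For a function $f$ on $\Omega$, let $\delta f(x)$ be the largest change of $f$ caused by changing the value at $x$. For a finite nonempty $B\subset\ZZ^{d-1}$ put $f_B=|B|^{-1}\sum_{w\in B}f\circ\tau_{(0,w)}$. We begin with a general estimate.

\begin{theorem}\label{thm:var}
Assume \eqref{ass:A}. There is a constant $C=C(r,l,\kappa)$ such that for every product measure $\nu$ on $\Omega$, every local function $f$, every finite nonempty $B\subset\ZZ^{d-1}$ and all $t,h\ge0$,
\begin{equation}\label{eq:var}
\Var_{\nu P_t}(P_hf_B)\le C\,\|\delta f\|_1^2\int_h^\infty(1+v)\Big(p_v(0)\wedge\frac1{|B|}\Big)\,dv .
\end{equation}
\end{theorem}

The proof takes its key idea from the work of Jakubowski and Serafin \cite{JS} on the fractional Burgers equation. They integrate the equation along the direction of the drift. This removes the nonlinearity and leaves the linear semigroup in dimension $d-1$. Together with monotonicity, it gives bounds for data of any size. For the local equation the same integration appears in \cite{EVZ}. We apply it to the difference of two configurations. Summed along the drift, the law of a single discrepancy is exactly $p_t$, whatever the other particles do. This elementary identity bounds the influence of each jump on the future, and the standard variance formula for a Markov semigroup (cf.\ \cite[Section I.4]{L85}) then gives \eqref{eq:var}.

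The right-hand side of \eqref{eq:var} does not depend on $t$, and it tends to zero as $|B|\to\infty$. So a mixture of phases like the one in \cite{ABL} cannot form, even in infinite time. In the second part of the paper we use this for the step initial distributions. For $s\in\RR$, let $\sigma_s$ be the product measure with
\[
\sigma_s\big(\eta(x)=1\big)=\rho+(1-2\rho)\big(0\vee(x_1-s)\wedge1\big).
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{ass:A}; for instance, let the jumps be nearest neighbour and $d\ge6$. For every $0<\rho<1/2$ there is a family $(\mu_s)_{s\in\RR}$ of stationary shocks in $\cS_\rho$ with the following properties.
\begin{enumerate}
\item $\sigma_sP_t\to\mu_s$ weakly as $t\to\infty$.
\item We have $\mu_{s+1}=\tau_{-e_1}\mu_s$. If $s\le s'$, then $\mu_{s'}\le\mu_s$ stochastically and
\begin{equation}\label{eq:mass}
\sum_{n\in\ZZ}\Big(\mu_s\big(\eta(n,0)\big)-\mu_{s'}\big(\eta(n,0)\big)\Big)=(1-2\rho)(s'-s).
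\end{equation}
\item The bound \eqref{eq:var} holds with $\mu_s$ in place of $\nu P_t$. The measure $\mu_s$ is extremal among all stationary measures, and it is not a product measure.
\item $\cS_\rho$ consists exactly of the mixtures $\int\mu_s\,m(ds)$, where $m$ is a probability measure on $\RR$.
\end{enumerate}
\end{theorem}

\begin{rem}
The measures $\mu_s$ are analogues, for a driven system, of Dobrushin's interface states \cite{Dob}. We do not claim that \eqref{ass:A} is optimal. Heuristically, the fluctuations of the two phases are carried into the shock and then spread only in the transverse directions. This suggests that the height of the shock has variance of order $\int_0^tp_v(0)\,dv$, in agreement with the width $t^{1/4}$ observed for $d=2$ in \cite{ACJL}. For nearest neighbour jumps one may therefore expect stationary shocks exactly when $d\ge4$. The nearest neighbour cases $2\le d\le5$ are not decided here.
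\end{rem}

Section 2 fixes the notation and collects facts about the basic coupling, by the methods of \cite{L76,BLM}. Section 3 contains the conservation law for a discrepancy and the proof of Theorem \ref{thm:var}. Theorem \ref{thm:main} is proved in Section 4.

\section{Preliminaries}
\subsection{Notation}
All measures are probability measures, limits of measures are weak limits, and $\mu(f)=\int f\,d\mu$. A function is local if it depends on finitely many sites. The symbol $\lesssim$ hides a constant depending only on $r,l,\kappa$, and $\approx$ means that both $\lesssim$ and $\gtrsim$ hold. We put $B_\ell=[-\ell,\ell]^{d-1}\cap\ZZ^{d-1}$.

A \emph{Ces\`aro limit} of a family $(\mu_t)$ is a limit of $T^{-1}\int_0^T\mu_t\,dt$ along a sequence $T\to\infty$. For a Feller process on a compact space, the Ces\`aro limits of the laws at time $t$ are stationary.

Two measures are \emph{comparable} if one is stochastically smaller than the other. Comparable measures with equal one-site marginals coincide.

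The word \emph{ergodic} always refers to the translations $\tau_{(0,w)}$. A planar measure which is absolutely continuous with respect to an ergodic one is equal to it. We use this in the following form.
\begin{itemize}
\item[(E)] If $\pi$ is a planar measure on $\Omega^2$, then conditioning $\pi$ on an event of positive probability which is invariant under all $\tau_{(0,w)}$ does not change an ergodic marginal.
\end{itemize}

\subsection{The basic coupling}
To each ordered pair $(x,y)$ attach an independent Poisson clock of rate $c(y-x)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. Running two configurations $\eta,\zeta$ with the same clocks gives the basic coupling. It is a Feller process, with generator $\bar L$ and semigroup $\bar P_t$, and it preserves the order $\eta\le\zeta$. Local functions form a core for $L$ and $\bar L$ \cite[Chapters I and VIII]{L85}.

A site where $\eta\ne\zeta$ is a \emph{discrepancy}, and its sign is that of $\eta-\zeta$. If $x$ and $y$ are discrepancies of opposite signs, a ring at $(x,y)$ annihilates both. In all other cases a ring can only move a discrepancy from one of these two sites to the other, keeping its sign.

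Let $\pi$ be a planar measure on $\Omega^2$ and let $x=(n,0)$. Define
\begin{align*}
D^\pi(n)&=\pi\big(\eta(x)\ne\zeta(x)\big),\\
A^\pi(n)&=\sum_y\big(c(y-x)+c(x-y)\big)\,\pi(x,y\text{ are discrepancies of opposite signs}).
\end{align*}
Let $\Phi^\pi(n)$ be the mean rate at which discrepancies move from $x$ to $x+e_1$, minus the mean rate of the reverse moves. Since $\pi$ is planar, transverse moves into $x$ and out of $x$ have the same mean rate. Hence
\begin{equation}\label{eq:balance}
\begin{split}
\pi\big(\bar L|\eta(x)-\zeta(x)|\big)&=\Phi^\pi(n-1)-\Phi^\pi(n)-A^\pi(n),\\
|\Phi^\pi(n)|&\le(r+l)\big(D^\pi(n)+D^\pi(n+1)\big).
\end{split}
\end{equation}
We write $D_t,A_t,\Phi_t$ for the quantities associated with $\pi\bar P_t$.

\begin{lemma}\label{lem:contr}
If $\pi$ is planar and $\sum_nD_0(n)<\infty$, then
\[
\sum_nD_t(n)+\int_0^t\sum_nA_v(n)\,dv=\sum_nD_0(n),\qquad t\ge0.
\]
\end{lemma}
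\begin{proof}
By \eqref{eq:balance}, with $K=2(r+l)$,
\begin{equation}\label{eq:gronwall}
D_t(n)\le D_0(n)+K\int_0^t\big(D_v(n-1)+D_v(n)+D_v(n+1)\big)\,dv .
\end{equation}
Iterating this and using $D_v\le1$, we get $\sum_nD_t(n)\le e^{3Kt}\sum_nD_0(n)$. So $\Phi_v$ is summable, locally uniformly in $v$. Now integrate \eqref{eq:balance} in time and sum over $n$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $\pi$ be planar, and suppose that $\int_0^1A_t(n)\,dt=0$ for all $n$. Then $\pi$ is concentrated on ordered pairs, that is, on $\{\eta\le\zeta\}\cup\{\eta\ge\zeta\}$.
\end{lemma}
\begin{proof}
Otherwise some sites $x,y$ with $x_1\le y_1$ are discrepancies of opposite signs with positive probability. Choose a self-avoiding path from $x$ to $y$ all of whose steps have positive rate. If the clocks of these steps ring in order, sufficiently many times over, then in both configurations the particles on the path gather at its far end. After that the path does not contain discrepancies of both signs, so an annihilation has occurred on it.

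The total rate of the clocks touching the path is finite. Hence, with positive probability, these rings and no others touch the path during $[0,1]$. But the expected number of annihilations at a site $z$ during $[0,1]$ is $\int_0^1A_t(z_1)\,dt=0$, a contradiction.
\end{proof}

Let $\pi$ be planar and concentrated on ordered pairs. Applying (E) to the events $\{\eta\le\zeta\}$ and $\{\eta\ge\zeta\}$ gives the following.
\begin{itemize}
\item[(O)] If both marginals of $\pi$ are ergodic, then they are comparable. If they are ergodic and equal, then $\eta=\zeta$ almost surely.
\end{itemize}

\begin{lemma}\label{lem:far}
Let $\pi$ be planar, and let $\pi(\bar Lg)=0$ for every local $g$ which depends only on sites in a fixed half-space $\{x_1\le m\}$. If both marginals of $\tau_{ne_1}\pi$ tend to the same $\nu_\lambda$ as $n\to-\infty$, then
\[
\liminf_{n\to-\infty}\big(D^\pi(n)+D^\pi(n+1)\big)=0 .
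\]
The same holds for a half-space $\{x_1\ge m\}$ and $n\to\infty$.
\end{lemma}
\begin{proof}
Let $\pi'$ be a limit point of $N^{-1}\sum_{n=-N}^{-1}\tau_{ne_1}\pi$ as $N\to\infty$. It is invariant under all translations, and both its marginals are $\nu_\lambda$. It is stationary, because $\pi'(\bar Lg)=0$ for every local $g$. As $\Phi^{\pi'}$ is constant, \eqref{eq:balance} gives $A^{\pi'}=0$. By Lemma \ref{lem:order} and (O), $D^{\pi'}=0$. Thus a sequence of averages of $D^\pi(n)+D^\pi(n+1)$ over $-N\le n\le-1$ tends to zero. The other case is identical.
\end{proof}

\begin{cor}\label{cor:order}
Any two measures in $\cS_\rho$ have a planar coupling concentrated on ordered pairs.
\end{cor}
\begin{proof}
Start the basic coupling from the product of the two measures, and let $\pi$ be a Ces\`aro limit. It is a planar stationary coupling. By \eqref{eq:balance}, $\sum_{m<n\le m'}A^\pi(n)=\Phi^\pi(m)-\Phi^\pi(m')$. By Lemma \ref{lem:far}, the right-hand side tends to zero along suitable sequences $m\to-\infty$ and $m'\to\infty$. So $A^\pi=0$, and Lemma \ref{lem:order} applies.
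\end{proof}

\subsection{Densities and currents}
For a planar measure $\mu$ and $x=(n,0)$, put $u^\mu(n)=\mu(\eta(x))$ and
\[
j^\mu(n)=\mu\Big(r\,\eta(x)\big(1-\eta(x+e_1)\big)-l\,\eta(x+e_1)\big(1-\eta(x)\big)\Big).
\]
The transverse jumps cancel as before, so
\begin{equation}\label{eq:cont}
\frac{d}{dt}u^{\mu P_t}(n)=j^{\mu P_t}(n-1)-j^{\mu P_t}(n).
\end{equation}
In particular, $j^\mu$ is constant if $\mu$ is stationary.

The map $(R\eta)(x)=1-\eta(1-x_1,\tilde x)$ reverses the order and commutes with the dynamics.

We use one classification result, due to Liggett \cite{L76}; see also \cite[Theorem VIII.3.9(a)]{L85}. It requires that, of any two sites, one can be reached from the other by jumps of positive rate, which is the case here.
\begin{itemize}
\item[(L)] Every stationary measure invariant under all translations of $\ZZ^d$ is a mixture of the measures $\nu_\lambda$, $0\le\lambda\le1$.
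\end{itemize}

\section{General results}
\subsection{A conservation law for one discrepancy}
Let $q_t(n)$ be the probability that a Poisson variable of mean $2(r+l)t$ is at least $|n|$. Then
\begin{equation}\label{eq:q}
\sum_{n\in\ZZ}q_t(n)^2\le\sum_{n\in\ZZ}q_t(n)=1+4(r+l)t .
\end{equation}
Put $k_t(x)=q_t(x_1)\,p_t(\tilde x)$. The identity \eqref{eq:marginal} below is the lattice counterpart of the integral conservation law in \cite[Section 3.1]{JS}.

\begin{lemma}\label{lem:marginal}
Let two initial configurations differ only at the site $z$. Under the basic coupling they differ at time $t$ at exactly one site $Z_t$, and
\begin{align}
\sum_{x_1\in\ZZ}\PP(Z_t=x)&=p_t(\tilde x-\tilde z),\label{eq:marginal}\\
\PP(Z_t=x)&\le k_t(x-z).\label{eq:kernel}
\end{align}
\end{lemma}
\begin{proof}
A single discrepancy can only move. Suppose it is at $y$, and let $y'=y+(0,w)$. If $y'$ is empty in both configurations, the discrepancy moves to $y'$ exactly when the clock $(y,y')$ rings. If $y'$ is occupied in both, it moves there exactly when the clock $(y',y)$ rings. Since $\kappa$ is even, the rate is $\kappa(w)$ in either case.

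Let $N_t$ count the rings, up to time $t$, of the four clocks which join the current position of the discrepancy with its two neighbours in the first direction. Their total rate is $2(r+l)$. These rings do not change $\tilde Z$, and transverse rings do not change $N$. So the jump rates of the pair $(N_t,\tilde Z_t)$ do not depend on the state of the system. The pair therefore solves the martingale problem of a Poisson process of rate $2(r+l)$ and an independent walk with rates $\kappa$, and this determines its law. This proves \eqref{eq:marginal}. The first coordinate of $Z_t$ differs from $z_1$ by at most $N_t$, which gives \eqref{eq:kernel}.
\end{proof}

\begin{cor}\label{cor:infl}
For every local $f$ and $t\ge0$ we have $\delta(P_tf)\le k_t*\delta f$ on $\ZZ^d$.
\end{cor}
\begin{proof}
If $\eta$ and $\zeta$ differ only at $z$, then $|P_tf(\eta)-P_tf(\zeta)|\le\EE\,\delta f(Z_t)$. Apply \eqref{eq:kernel} and note that $k_t$ is even.
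\end{proof}

\subsection{Proof of Theorem \ref{thm:var}}
We first recall how the variance is controlled by the influences.

\begin{lemma}\label{lem:variance}
Let $\nu$ be a product measure, and let $g$ be continuous with $\|\delta g\|_1<\infty$. Then
\[
\Var_{\nu P_t}(g)\lesssim\|\delta(P_tg)\|_2^2+\int_0^t\|\delta(P_vg)\|_2^2\,dv .
\]
\end{lemma}
\begin{proof}
The continuous functions with summable influences form an algebra. By \cite[Theorem I.3.9]{L85}, this algebra is preserved by $P_t$ and lies in the domain of the generator, which acts on it by \eqref{eq:gen}. For $G$ in the algebra,
\[
\Gamma(G):=L(G^2)-2G\,LG\le\sum_{x,y}c(y-x)\big(\delta G(x)+\delta G(y)\big)^2\lesssim\|\delta G\|_2^2 .
\]
Differentiating $P_{t-v}\big((P_vg)^2\big)$ in $v$ gives $P_t(g^2)-(P_tg)^2=\int_0^tP_{t-v}\Gamma(P_vg)\,dv$. Therefore
\[
\Var_{\nu P_t}(g)=\Var_\nu(P_tg)+\int_0^t\nu P_{t-v}\big(\Gamma(P_vg)\big)\,dv .
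\]
Finally, revealing the independent initial values one at a time gives the Efron--Stein bound $\Var_\nu(G)\le\frac14\|\delta G\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Let $\chi$ be the uniform probability on $B$. The function $\delta(f_B)$ is at most the convolution of $\delta f$ with $\chi$ in the transverse variable. By Young's inequality,
\[
\|p_v*\chi\|_2^2\le\|p_v\|_2^2\wedge\|\chi\|_2^2=p_{2v}(0)\wedge|B|^{-1}.
\]
Hence Corollary \ref{cor:infl} and \eqref{eq:q} give
\[
\|\delta(P_vf_B)\|_2^2\lesssim\|\delta f\|_1^2\,V(v),\qquad V(v):=(1+v)\big(p_{2v}(0)\wedge|B|^{-1}\big).
\]
Lemma \ref{lem:variance} with $g=P_hf_B$ now yields
\[
\Var_{\nu P_t}(P_hf_B)\lesssim\|\delta f\|_1^2\Big(V(t+h)+\int_h^\infty V(v)\,dv\Big).
\]
Let $I(h)$ be the integral in \eqref{eq:var}. Since $p_v(0)$ is nonincreasing in $v$, we have $\int_h^\infty V\le I(h)$. If $v\ge1$, then integration over $[v,2v]$ shows that $V(v)\le I(v)$. If $v\le1$, then $V(v)\le2/|B|$ and $I(v)\ge p_2(0)/|B|$. Thus $V(t+h)\lesssim I(t+h)\le I(h)$.
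\end{proof}

By \eqref{ass:A} and dominated convergence, the right-hand side of \eqref{eq:var} tends to zero if $h\to\infty$ or $|B|\to\infty$.

\begin{cor}\label{cor:erg}
Assume \eqref{ass:A}, and let $\nu$ be a planar product measure. Every limit point $\mu$ of $\nu P_t$ is ergodic and satisfies \eqref{eq:var} with $\mu$ in place of $\nu P_t$.
\end{cor}
\begin{proof}
The bound passes to the limit because $P_hf_B$ is continuous. In particular $\Var_\mu(f_{B_\ell})\to0$ for every local $f$. By the mean ergodic theorem, $\mu$ is ergodic.
\end{proof}

\section{The stationary shock}
From now on \eqref{ass:A} is assumed and $0<\rho<1/2$ is fixed.

\subsection{Existence}
Let $0\le s\le1$, and write $u^s_t$ and $j^s_t$ for the density and the current of $\sigma_sP_t$. The basic coupling gives
\begin{equation}\label{eq:sandwich}
\nu_\rho\le\tau_{-e_1}\sigma_0P_t=\sigma_1P_t\le\sigma_sP_t\le\sigma_0P_t\le\nu_{1-\rho}.
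\end{equation}
The measure $\sigma_0P_t$ is invariant under $R$, so $u^0_t(0)+u^0_t(1)=1$. By \eqref{eq:sandwich}, $u^0_t$ is nondecreasing. Hence
\begin{equation}\label{eq:half}
\rho\le u^0_t(n)\le\tfrac12,\qquad n\le0,\quad t\ge0 .
\end{equation}

We can couple $\sigma_s$ and $\nu_\rho$ so that they agree on $\{x_1\le0\}$. By Corollary \ref{cor:infl}, for every local $f$,
\[
\big|\tau_{ne_1}\sigma_sP_t(f)-\nu_\rho(f)\big|\le\sum_x\delta f(x)\sum_{m\ge1}q_t(x_1+n-m),
\]
which tends to zero as $n\to-\infty$. In the same way $\tau_{ne_1}\sigma_sP_t\to\nu_{1-\rho}$ as $n\to\infty$. In particular $j^s_t(n)\to J(\rho)=J(1-\rho)$ as $|n|\to\infty$. Summing \eqref{eq:cont} over $n$ and using dominated convergence in time, we obtain
\begin{gather}
a(t):=\sum_{n\le0}\big(u^0_t(n)-\rho\big)=\int_0^t\big(J(\rho)-j^0_v(0)\big)\,dv,\label{eq:a}\\
\sum_{n\in\ZZ}\big(u^0_t(n)-u^s_t(n)\big)=(1-2\rho)s .\label{eq:masst}
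\end{gather}

\begin{prop}\label{prop:exist}
Let $\mu$ be a stationary measure in the closed convex hull of $\{\sigma_0P_t:t\ge0\}$. If $j^\mu\le J(\rho)$, then $\mu\in\cS_\rho$. In particular, every Ces\`aro limit of $\sigma_0P_t$ belongs to $\cS_\rho$.
\end{prop}
\begin{proof}
The measure $\mu$ is planar and invariant under $R$. By \eqref{eq:sandwich}, $\tau_{ne_1}\mu$ is stochastically nondecreasing in $n$. So it has a limit $\mu_-$ as $n\to-\infty$, which is stationary and invariant under all translations. By (L), $\mu_-=\int\nu_\lambda\,\gamma(d\lambda)$ for some $\gamma$.

We claim that $\gamma$ is concentrated on $[\rho,\frac12]$. Consider the local function
\[
g_\ell(\eta)=\operatorname{dist}\Big(\frac1{|B_\ell|}\sum_{w\in B_\ell}\eta(0,w),\ [\rho,\tfrac12]\Big).
\]
By \eqref{eq:half} and Theorem \ref{thm:var}, there are numbers $\varepsilon_\ell\to0$ such that
\[
\tau_{ne_1}\sigma_0P_t(g_\ell)\le\varepsilon_\ell\qquad\text{for all } n\le0 \text{ and } t\ge0.
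\]
This inequality is preserved by convex combinations and limits, so $\mu_-(g_\ell)\le\varepsilon_\ell$. Letting $\ell\to\infty$ and using the law of large numbers for each $\nu_\lambda$, we get $\int\operatorname{dist}(\lambda,[\rho,\frac12])\,\gamma(d\lambda)=0$. This is the claim.

The current of $\mu$ is constant, hence $\int J\,d\gamma=j^{\mu_-}=j^\mu\le J(\rho)$. Since $J$ is strictly increasing on $[\rho,\frac12]$, the measure $\gamma$ is the point mass at $\rho$. This gives the first limit in \eqref{eq:shock}, and the second follows from the invariance under $R$.

Finally, $a(t)\ge0$ by \eqref{eq:half}. So \eqref{eq:a} shows that every Ces\`aro limit of $\sigma_0P_t$ has current at most $J(\rho)$.
\end{proof}

\subsection{Convergence}
To remove the time average, we compare the process with its own shift in time.

\begin{lemma}\label{lem:shift}
For $0\le s\le1$ and $h>0$ there is a planar coupling $\pi$ of $\sigma_sP_h$ and $\sigma_s$ for which $W_s(h):=\sum_nD^\pi(n)$ is finite. The couplings can be chosen so that $W_0(h)/h\to0$ as $h\to\infty$.
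\end{lemma}
\begin{proof}
Let $\eta_t$ be the process started from $\sigma_s$. We define a second exclusion process $\eta^-_t$. It starts from the same values as $\eta_t$ on $\{x_1\le0\}$, and it uses the clocks of $\eta_t$ for all pairs of sites which meet this half-space. Its other clocks are new and independent, and so are its other initial values, which have mean $\rho$. Define $\eta_t^+$ in the same way, with $\{x_1\ge2\}$ and $1-\rho$.

No pair with positive rate meets both half-spaces. Thus $\eta_h^-$ and $\eta_h^+$ are independent, with laws $\nu_\rho$ and $\nu_{1-\rho}$. Let $\zeta$ equal $\eta_h^-$ on $\{x_1\le0\}$ and $\eta_h^+$ on $\{x_1\ge2\}$. On $\{x_1=1\}$ give it new independent values with the mean prescribed by $\sigma_s$. Then $\zeta$ has law $\sigma_s$, and we take for $\pi$ the law of $(\eta_h,\zeta)$.

We estimate the contribution of $n\le0$ to $W_s(h)$. The contribution of $n\ge2$ is treated in the same way, and that of $n=1$ is at most one. Let $D_t$ refer to the pair $(\eta_t,\eta_t^-)$. On functions of the sites in $\{x_1\le0\}$ this pair evolves according to $\bar L$. So for $n\le0$ the derivative of $D_t(n)$ is given by \eqref{eq:balance}, and \eqref{eq:gronwall} holds with $D_0(n)=0$. Iterating \eqref{eq:gronwall} gives $D_t(n)\le(3Kt)^{|n|}/|n|!$. We may therefore sum \eqref{eq:balance} over $n\le m$, for any $m\le0$, and obtain
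\begin{equation}\label{eq:W}
\sum_{n\le0}D_h(n)\le|m|+(r+l)\int_0^h\big(D_t(m)+D_t(m+1)\big)\,dt .
\end{equation}
In particular the sum is finite.

Now let $s=0$. Any sequence $h\to\infty$ has a subsequence along which the time averages over $[0,h]$ of the law of $(\eta_t,\eta_t^-)$ converge to a measure $\pi'$. Its first marginal is in $\cS_\rho$ by Proposition \ref{prop:exist}, and its second marginal is $\nu_\rho$. Moreover, $\pi'(\bar Lg)=0$ for local $g$ depending only on $\{x_1\le0\}$. Along this subsequence, \eqref{eq:W} gives
\[
\limsup\frac1h\sum_{n\le0}D_h(n)\le(r+l)\inf_{m\le0}\big(D^{\pi'}(m)+D^{\pi'}(m+1)\big).
\]
The infimum is zero by Lemma \ref{lem:far}.
\end{proof}

\begin{prop}\label{prop:conv}
For $0\le s\le1$ the measures $\sigma_sP_t$ converge to an ergodic measure $\mu_s\in\cS_\rho$, and
\begin{equation}\label{eq:mass01}
\sum_n\big(u^{\mu_0}(n)-u^{\mu_s}(n)\big)=(1-2\rho)s .
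\end{equation}
\end{prop}
\begin{proof}
Let $\mu$ be the limit of $\sigma_sP_{t_k}$ for some $t_k\to\infty$, and let $h>0$. Then $\mu P_h$ is also a limit point of $\sigma_sP_t$. By Corollary \ref{cor:erg}, all these limit points are ergodic.

\emph{Step 1: $\mu$ and $\mu P_h$ are comparable.} Start the basic coupling from the measure $\pi$ of Lemma \ref{lem:shift}. Passing to a subsequence, we may assume that $\pi\bar P_{t_k}\to\pi'$. The marginals of $\pi'$ are $\mu P_h$ and $\mu$. By the Feller property and Lemma \ref{lem:contr},
\[
\int_0^1A^{\pi'\bar P_v}(n)\,dv=\lim_{k\to\infty}\int_{t_k}^{t_k+1}A_v(n)\,dv=0 .
\]
The claim follows from Lemma \ref{lem:order} and (O).

\emph{Step 2: the case $s=0$.} All limit points are invariant under $R$, which reverses the order. So two comparable limit points are equal. By Step 1, $\mu$ is stationary. Lemma \ref{lem:contr} applied to $\pi$ also gives $|a(t+h)-a(t)|\le W_0(h)$ for all $t$. Taking $t=t_k$ and using \eqref{eq:a}, we get in the limit
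\[
h\,|J(\rho)-j^\mu|\le W_0(h).
\]
Divide by $h$ and let $h\to\infty$. Then $j^\mu=J(\rho)$, and $\mu\in\cS_\rho$ by Proposition \ref{prop:exist}. By Corollary \ref{cor:order} and (O), any two limit points are comparable, hence equal. Thus $\sigma_0P_t$ converges to an ergodic measure $\mu_0\in\cS_\rho$.

\emph{Step 3: general $s$.} By \eqref{eq:sandwich},
\[
0\le u^0_t(n)-u^s_t(n)\le u^0_t(n)-u^0_t(n-1).
\]
The sequence on the right has sum $1-2\rho$. By Step 2 it converges pointwise to a sequence with the same sum, so it converges in $\ell^1$. We may therefore pass to the limit in \eqref{eq:masst}. Every limit point $\mu$ thus satisfies \eqref{eq:mass01} in place of $\mu_s$, and so two comparable limit points are again equal. By Step 1, $\mu$ is stationary. By \eqref{eq:sandwich}, $\tau_{-e_1}\mu_0\le\mu\le\mu_0$, hence $\mu\in\cS_\rho$. Corollary \ref{cor:order} and (O) show once more that the limit point is unique.
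\end{proof}

Since $\sigma_{s+1}=\tau_{-e_1}\sigma_s$, the limit $\mu_s$ exists for every $s\in\RR$, and $\mu_{s+1}=\tau_{-e_1}\mu_s$. For $s\le s'$ we have $\sigma_{s'}\le\sigma_s$, hence $\mu_{s'}\le\mu_s$. Formula \eqref{eq:mass} follows by adding translates of \eqref{eq:mass01}.

\subsection{Uniqueness}
\begin{prop}\label{prop:uniq}
Every $\mu\in\cS_\rho$ is a mixture of the measures $\mu_s$, $s\in\RR$.
\end{prop}
\begin{proof}
Write $u_s=u^{\mu_s}$. These sequences are distinct and nonincreasing in $s$. They tend pointwise to $\rho$ as $s\to\infty$ and to $1-\rho$ as $s\to-\infty$. By the ergodic theorem, the limit
\[
U(n)=\lim_{\ell\to\infty}U_\ell(n),\qquad U_\ell(n)=\frac1{|B_\ell|}\sum_{w\in B_\ell}\eta(n,w),
\]
exists $\mu$-almost surely and is a conditional expectation of each $U_\ell(n)$. By Jensen's inequality and \eqref{eq:shock},
\[
\limsup_{n\to-\infty}\mu\big(|U(n)-\rho|^2\big)\le\lim_{n\to-\infty}\mu\big(|U_\ell(n)-\rho|^2\big)=\frac{\rho(1-\rho)}{|B_\ell|}.
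\]
So $U(n)\to\rho$ in probability as $n\to-\infty$. Likewise $U(n)\to1-\rho$ as $n\to\infty$.

Let $\pi_s$ be the coupling of $\mu$ and $\mu_s$ from Corollary \ref{cor:order}, with $\eta$ of law $\mu$. Since $\mu_s$ is ergodic, the second configuration $\zeta$ has the densities $u_s$ almost surely. Hence, $\mu$-almost surely, for every rational $s$ either $U\le u_s$ or $U\ge u_s$. Put
\[
S=\sup\{s\in\QQ:U\le u_s\}.
\]
If $S=\infty$, then $U\le\rho$. If $S=-\infty$, then $U\ge1-\rho$. Both events have probability zero by the previous paragraph.

Fix $N\ge1$ and $k\in\ZZ$ such that the invariant event $E=\{k/N\le S<(k+1)/N\}$ has positive probability. Put $s=(k-1)/N$ and $s'=(k+1)/N$. On $E$ the inequality $U\ge u_s$ fails, because $U\le u_{s''}$ for some $s''>s$. So $\eta\le\zeta$ holds $\pi_s$-almost surely on $E$. On $E$ the inequality $U\le u_{s'}$ also fails, so $\eta\ge\zeta$ holds $\pi_{s'}$-almost surely there. By (E),
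\[
\mu_{s'}\le\mu(\,\cdot\mid E)\le\mu_s .
\]
The same bounds hold for $\mu_v$ whenever $s\le v\le s'$. By \eqref{eq:mass} and monotone couplings with $\mu_s$, we conclude that for such $v$ and every local $f$,
\[
|\mu(f\mid E)-\mu_v(f)|\le\frac4N\|\delta f\|_1 .
\]
Average this over the law $m$ of $S$ and let $N\to\infty$. This gives $\mu=\int\mu_v\,m(dv)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts 1 and 2 are Proposition \ref{prop:conv} and the paragraph following it. Part 4 is Proposition \ref{prop:uniq}, together with the fact that mixtures of the $\mu_s$ satisfy \eqref{eq:shock} by dominated convergence. It remains to prove part 3.

The variance bound is given by Corollary \ref{cor:erg}. Suppose that $\mu_s=\frac12(\mu'+\mu'')$ with $\mu'$ and $\mu''$ stationary. Then, for every local $f$,
\[
|\mu'(f)-\mu_s(f)|=\big|\mu'\big(P_hf-\mu_s(f)\big)\big|\le2\Var_{\mu_s}(P_hf)^{1/2},
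\]
which tends to zero as $h\to\infty$. So $\mu'=\mu_s$, and $\mu_s$ is extremal.

Finally, suppose that $\mu_s$ is a product measure. For $x=(n,0)$ put
\[
g(\eta)=\big(\eta(x)-u_s(n)\big)\big(\eta(x+e_1)-u_s(n+1)\big).
\]
A clock involving only one of the sites $x$, $x+e_1$ contributes nothing to $\mu_s(Lg)$, because the other factor is independent and centred. A jump from $x$ to $x+e_1$ changes $g$ by $u_s(n+1)-u_s(n)$, and the reverse jump changes it by the opposite amount. Therefore
\[
0=\mu_s(Lg)=\big(u_s(n+1)-u_s(n)\big)\,j^{\mu_s}.
\]
By \eqref{eq:shock}, $j^{\mu_s}=J(\rho)>0$. So $u_s$ is constant, which contradicts \eqref{eq:shock}.
\end{proof}

\end{document}
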